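\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\Orth}{\mathrm O}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\mean}{\mathbf E}

\begin{document}

\title{The slopes of Heegner divisors on orthogonal modular varieties and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how strongly a modular form for an even lattice of
signature $(2,n)$ can vanish along Heegner divisors: under a mild
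condition on the discriminant group, the Riemann--Roch count of
conditions is sharp up to an explicit factor that is bounded in terms of $n$.
This gives the slope of every Noether--Lefschetz divisor on the moduli
space of K3 surfaces of degree $2d$, up to absolute constants. For the
nodal divisor the slope has exact order $d^{-1/38}$. For lattices of
large rank we obtain an asymptotic formula.
\end{abstract}

\section{Introduction}

Much of the birational geometry of a moduli space is governed by the
position of its effective cone relative to the Hodge class $\lambda$
and a divisor $P$ of special objects. The basic invariant is the
\emph{slope}, the infimum of those $s$ for which $s\lambda-P$ is
effective. For the moduli spaces of curves and of abelian varieties,
with $P$ the boundary, the asymptotic behaviour of the slope has been
studied for a long time: see Tai \cite{Ta}, the survey \cite{CFM} and the recent
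paper of Bakker and Grushevsky \cite{BG}. Here we consider the same
problem for the moduli spaces $\cF_{2d}$ of quasi-polarised K3
surfaces of degree $2d$, and for other modular varieties of orthogonal
type. The divisors $P$ are now the Noether--Lefschetz, or Heegner,
divisors.

These divisors span the rational Picard group of $\cF_{2d}$ \cite{BLMM}. The
problem of describing the effective cone was raised by Peterson
\cite{Pe} and by Bruinier and M\"oller \cite{BM}. Their work and
\cite{BBFW} deal with the subcone generated by the Noether--Lefschetz
divisors themselves. The slope involves all effective divisors, and
two general estimates for it are available. An upper bound comes from
comparing the dimension of a space of modular forms with the number of
conditions imposed by vanishing along $P$. This is Tai's method,
carried out for orthogonal groups by Gritsenko, Hulek and Sankaran
\cite{GHS1}, \cite{GHS2} and by Ma \cite{Ma}. A lower bound comes from
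Bruinier's formula \cite{Br} for the volume of the divisor of a
modular form. For the nodal divisor in $\cF_{2d}$ the two estimates read
$$
d^{-1/2}\ll s\ll d^{-1/38},
$$
and we know of no earlier result that narrows the gap. We shall show
that the upper bound is the true order of magnitude.

Let $L$ be an even lattice of signature $(2,n)$ and put $D=|\det L|$.
Let $\ell$ be the least number of generators of $L^\vee/L$. Throughout
the paper we assume that
$$
\rho:=n+2-\ell\ \ge\ 14 .
$$
To a Heegner divisor $P$, defined by primitive vectors of norm $-2m$
in $L^\vee$, we attach the number
\begin{equation}\label{eq:beta}
\beta(P)=\frac{(2\pi)^{n/2+1}\,m^{n/2}}{\Gamma(n/2+1)\sqrt D}.
\end{equation}
Take distinct Heegner divisors $P_1,\dots,P_M$ with $M\le\sqrt D$ and
real numbers $t_i\ge0$. We ask whether there is a non-zero modular
form, of some weight $k>0$, that vanishes to order at least $t_ik$
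along each $P_i$. The answer is controlled by the single quantity
$$
S=\sum_{i=1}^M\beta(P_i)\bigl((1+t_i)^n-1\bigr).
$$
The dimension count shows that such a form exists if $S\le0.98$. Our
main result (Theorem~\ref{thm:main}) is the converse: if such a form
exists, then
$$
S\ \le\ n^7\Bigl(1+\frac8n+11\cdot2^{-\rho/8}\Bigr)^n .
$$
The right-hand side involves neither $D$ nor the divisors, and it is
$O(n^7)$ as soon as $\rho\ge8\log_2n$.

Two examples illustrate this. Let $P\subset\cF_{2d}$ be an irreducible
Noether--Lefschetz divisor whose general member has Picard lattice of
determinant $-e$. Then
$$
s(P)\asymp\max\bigl(e^{1/2}d^{-10/19},\ e^{19/2}d^{-10}\bigr)
$$
with absolute implied constants (Theorem~\ref{thm:K3}). The nodal
divisor has $e=4d$. For the even unimodular lattice
$II_{2,n}$, the supremum of the order of vanishing along the
$(-2)$-hyperplanes divided by the weight is asymptotic to
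$\sqrt{n/(4\pi\mathrm e)}$ (Corollary~\ref{cor:large}). In fixed
dimension we obtain the order of magnitude only. Whether
$d^{1/38}s$ converges for the nodal divisor remains open.

The proof studies the function $f=\|F\|^{1/2k}$, where $\|F\|$ is the
pointwise Petersson norm of a cusp form of weight $k$. If $F$ vanishes to high
order along $P$, then the mean of $f$ over a tube around $P$ keeps
growing until the radius is large. On the other hand, a spectral gap
keeps $f$ close to a constant. These two facts are incompatible once the
tubes cover the modular variety evenly, and Siegel's formula for pairs of
vectors shows that they do so as soon as their volume is large
enough. The ingredients have well-known precedents. Tubes are used to bound
multiplicities by Hwang and To \cite{HT} and by Bakker and Tsimerman
\cite{BT}, although their neighbourhoods are embedded and ours overlap
heavily. Holomorphic objects are played off against a spectral gap in
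\cite{LY} and \cite{Ab}. The use of second moments of lattice point
counts goes back to Rogers \cite{Ro}.

In Section~\ref{sec:forms} we fix notation, recall the two known
estimates and describe the tubes. In Section~\ref{sec:means} we
compute the mean and bound the variance of the number of tubes through
a point. Section~\ref{sec:main} contains the proof of the main
theorem, and Section~\ref{sec:appl} treats the examples.

\section{Modular forms and Heegner divisors}\label{sec:forms}

We write $Q(v)=(v,v)/2$. Note that our assumption implies $n\ge12$.
Let $\cD$ be one of the two components of
$$
\{[Z]\in\PP(L\otimes\CC);\ (Z,Z)=0,\ (Z,\overline Z)>0\}.
$$
We identify $[Z]\in\cD$ with the oriented positive plane $x$ spanned
by the real and imaginary parts of $Z$. Let $\Gamma=\widetilde\Orth^+(L)$ be the
group of isometries of $L$ that preserve $\cD$ and act trivially on
$L^\vee/L$. A modular form of weight $k$ is a $\Gamma$-invariant
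holomorphic function $F$ on the cone over $\cD$, homogeneous of degree
$-k$. Its norm $\|F\|=|F(Z)|(Z,\overline Z)^{k/2}$ is a function on
$\Gamma\backslash\cD$, which is bounded if $F$ is a cusp form.

We give $\cD$ the invariant metric with K\"ahler form
$$
\omega=-2i\,\partial\overline\partial\log(Z,\overline Z),
$$
so that $\omega/4\pi$ represents the class $\lambda$ of the bundle of
forms of weight one. Volumes are computed with the top power of
$\omega/4\pi$. We fix a neat normal subgroup $\Gamma'\subset\Gamma$ of
finite index. It lies in the identity component $G$ of
$\Orth(L\otimes\RR)$. For a function $f$ on $X=\Gamma'\backslash\cD$,
we denote by $\mean f$ and $\Var f$ its mean and variance for the
invariant probability measure.

Let $\gamma\in L^\vee/L$ and $m>0$ satisfy $m+Q(\gamma)\in\ZZ$, and put
$$
R(m,\gamma)=\{v\in\gamma+L;\ Q(v)=-m,\ v\text{ primitive in }L^\vee\}.
$$
This set is $\Gamma$-invariant. The \emph{Heegner divisor}
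$P=P(m,\gamma)=P(m,-\gamma)$ is the image in $\Gamma\backslash\cD$ of
the hyperplanes $\cD_v=\cD\cap v^\perp$ with $v\in R(m,\gamma)$.
Orders of vanishing along $P$ are always measured on $\cD$.

Given distinct Heegner divisors $P_1,\dots,P_M$, we say that
$(t_1,\dots,t_M)\in\RR_{\ge0}^M$ is \emph{attained} if some non-zero
modular form of some weight $k>0$ vanishes to order at least $t_ik$
along $P_i$ for all $i$. For a single divisor, $\mu(P)$ denotes the
supremum of the attained values. Replacing $\Gamma$ by $\Gamma'$ does
not change these notions, because we can multiply together the translates of a
form.

\subsection{Proportionality}

Let $\Gamma'_v$ be the stabiliser of $v$ and put
$Y_v=\Gamma'_v\backslash\cD_v$. For a $\Gamma'$-invariant set $R$ of
vectors of norm $-2m$ in $L^\vee$ we define
$$
\delta(R)=\sum_{v\in\Gamma'\backslash R}\frac{\vol(Y_v)}{\vol(X)} .
$$
We write $\delta(P)$ for $\delta(R(m,\gamma))$, and $\deg P$ for the same
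sum taken over the orbits of hyperplanes instead of vectors. Thus
$\delta(P)/2\le\deg P\le\delta(P)$. Hirzebruch--Mumford
proportionality (\cite{Mu}, in the form given in \cite{GHS1}) says that
\begin{equation}\label{eq:HM}
\dim M_k(\Gamma')=\frac{\vol(X)}{n!}\,k^n+O(k^{n-1}),
\end{equation}
where $\vol(X)=\lambda^n$ is twice the Hirzebruch--Mumford volume. The
two estimates mentioned in the introduction take the following form.

\begin{proposition}[cf.\ \cite{GHS2}, \cite{Ma}, \cite{Br}]\label{prop:known}
If $\sum_i\deg P_i\,((1+t_i)^n-1)<1$, then $(t_i)$ is attained. If
$(t_i)$ is attained, then $\sum_it_i\deg P_i\le1$.
\end{proposition}

\begin{proof}
If $F\in M_k(\Gamma')$ vanishes to order at least $j$ along $\cD_v$,
then the restriction of $F/(v,Z)^j$ to $\cD_v$ lies in
$M_{k+j}(\Gamma'_v)$. It is zero exactly when the order exceeds $j$.
By \eqref{eq:HM} applied to $Y_v$, vanishing to order $\lceil tk\rceil$
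along $\cD_v$ therefore imposes at most
$$
\sum_{0\le j<tk}\dim M_{k+j}(\Gamma'_v)
=\frac{\vol(Y_v)}{n!}\bigl((1+t)^n-1\bigr)k^n+O(k^{n-1})
$$
conditions. Summing over the orbits of hyperplanes and comparing with
\eqref{eq:HM} gives the first claim. For the second, intersect the
divisor of $F$ with $\lambda^{n-1}$ on the Baily--Borel
compactification of $X$, on which $\lambda$ is ample. The result is
$k\vol(X)$, and the image of $Y_v$ has degree $\vol(Y_v)$.
\end{proof}

\subsection{Tubes}

Let $Q(v)=-m$, and let $v_x$ be the orthogonal projection of $v$ to the
plane $x\in\cD$. We measure the distance from $x$ to $\cD_v$ by
$$
c_v(x)=\Bigl(1+\frac{(v_x,v_x)}{2m}\Bigr)^{1/2}\ \ge1 .
$$

First fix $x$ and let $v$ vary. Write $v=(u,w)\in\RR^2\times\RR^n$ in
orthonormal coordinates for $x\oplus x^\perp$. With $c=c_v(x)$ we have
$|u|^2=2m(c^2-1)$ and $|w|^2=2mc^2$. Normalise Lebesgue measure $dv$
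so that $L$ has covolume one. The invariant measure $dv/dQ$ on the
quadric $Q=-m$ is then $D^{-1/2}|w|^{n-2}\,du\,dS$, where $dS$ is the
area element of the unit sphere in $\RR^n$. Integrating out the
directions of $u$ and $w$ leaves
\begin{equation}\label{eq:radial}
D^{-1/2}(2mc^2)^{n/2-1}\cdot4\pi mc\,dc\cdot
\frac{2\pi^{n/2}}{\Gamma(n/2)}=\beta\,d(c^n),
\end{equation}
with $\beta$ as in \eqref{eq:beta}.

Now fix $v$ and let $x$ vary. Put $e_0=v/\sqrt{2m}$. Let $\Phi_v$ be
the space of orthonormal pairs $(e_1,e_2)$ in $v^\perp$ with
$[e_1+ie_2]\in\cD$. It is homogeneous under the stabiliser $G_v$. Each
such pair defines a holomorphic disc
\begin{equation}\label{eq:disc}
Z(z)=(e_1+ie_2)+2z\,e_0+z^2(e_1-ie_2),\qquad|z|<1,
\end{equation}
which meets $\cD_v$ orthogonally at $z=0$. On this disc
\begin{equation}\label{eq:ondisc}
(Z,\overline Z)=2(1-|z|^2)^2,\qquad c_v=\frac{1+|z|^2}{1-|z|^2}.
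\end{equation}
Rotating $z$ has the same effect as rotating the pair $(e_1,e_2)$.
Taking $z$ real and positive gives a $G_v$-equivariant diffeomorphism
$\Phi_v\times(1,\infty)\to\cD\setminus\cD_v$, with $c_v$ as second
coordinate. For a bounded continuous function $f$ on $X$, let
$B_v(f,c)$ be the mean of $f$ over the level set $c_v=c$ in
$\Gamma'_v\backslash\cD$, taken with the invariant probability measure on
$\Gamma'_v\backslash\Phi_v$.

\begin{lemma}\label{lem:unfold}
Let $N_{R,a}(x)$ be the number of $v\in R$ with $c_v(x)\le a$. Then
$$
\mean(fN_{R,a})=\sum_{v\in\Gamma'\backslash R}\frac{\vol(Y_v)}{\vol(X)}
\int_1^aB_v(f,c)\,d(c^n).
$$
In particular $\mean N_{R,a}=\delta(R)(a^n-1)$.
\end{lemma}

\begin{proof}
By unfolding, the left side is $1/\vol(X)$ times the sum of the
integrals of $f$ over the tubes $\{c_v\le a\}\subset\Gamma'_v\backslash\cD$.
The volume form on $\cD\setminus\cD_v$ is the product of the invariant
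measure on $\Phi_v$ and a measure in $c$. Write $\cD=G/K$. Since $G$,
$G_v$ and $K$ are unimodular, the measure in $c$ on $G_v\backslash G/K$
can equally be computed on the quadric $G_v\backslash G$. By
\eqref{eq:radial} it is a multiple of $d(c^n)$.

To find the multiple, let $a\to1$. By \eqref{eq:ondisc}, the integral of $\omega/4\pi$ over
the disc $|z|\le\varepsilon$ is asymptotic to $2\varepsilon^2$, and so is the
corresponding value of $a-1$. Hence the volume of the tube is
asymptotic to $n(a-1)\vol(Y_v)$, and it must equal $(a^n-1)\vol(Y_v)$.
\end{proof}

\section{Computation of mean values}\label{sec:means}

Our tool is Siegel's formula \cite{Si}, in the form proved by Weil
\cite{We}. Let $j=1$ or $2$ and let
$\gamma_1,\dots,\gamma_j\in L^\vee/L$. Let $U_T$ be the variety of
linearly independent $j$-tuples of vectors with a given rational Gram
matrix $T$, which may be singular. It carries the gauge form
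$dv_1/dQ(v_1)$ if $j=1$, and $dv_1dv_2/dQ(v_1)\,dQ(v_2)\,d(v_1,v_2)$ if
$j=2$. For a measurable function $\varphi\ge0$ on $U_T(\RR)$ the
formula states that
\begin{equation}\label{eq:siegel}
\int_{\widetilde\Orth(L)\backslash\Orth(L\otimes\RR)}\
\sum_{\substack{\mathbf v\in U_T(\QQ)\\ v_i\in\gamma_i+L}}
\varphi(g^{-1}\mathbf v)\,dg
=\prod_p\alpha_p(T)\cdot\int_{U_T(\RR)}\varphi .
\end{equation}
Here $dg$ has total mass one, and $\alpha_p(T)$ is the volume of the set of
$\mathbf v\in U_T(\QQ_p)$ with $v_i\in\gamma_i+L_p$, where
$L_p=L\otimes\ZZ_p$. Weil's hypothesis $n+2>2j+2$ is satisfied. In
general the left side is an average over several classes. In our case there
is only one: since $\rho\ge2$, the lattice $L$ is unique in its genus
and $\Orth(L)$ surjects onto the isometry group of the discriminant
form \cite[Theorem 1.14.2]{Ni}.

\subsection{Local densities}

We put $\eta=2^{-\rho/2}\le1/128$.

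\begin{lemma}\label{lem:local}
Suppose that the values of $Q(v_i)$ and $(v_1,v_2)$ prescribed by $T$
agree modulo $\ZZ$ with those of the $\gamma_i$. Then
$$
\Bigl|\prod_p\alpha_p(T)-1\Bigr|\le2.3\,\eta\quad\text{if }j=1,\qquad
\prod_p\alpha_p(T)\le1+10.6\,\eta\quad\text{if }j=2.
$$
\end{lemma}

\begin{proof}
Let $q_B(\mathbf v)=\sum_iB_{ii}Q(v_i)+\sum_{i<k}B_{ik}(v_i,v_k)$, and let
$q_B(T)$ be its value on $U_T$. By Fourier inversion (see \cite{We}),
$\alpha_p(T)=\sum_BG(B)$. The sum runs over symmetric $j\times j$
matrices with entries in $\QQ_p/\ZZ_p$, and $G(B)$ is the mean of
$\exp2\pi i(q_B(\mathbf v)-q_B(T))$ over $v_i\in\gamma_i+L_p$. Clearly
$G(0)=1$.

Squaring and substituting $\mathbf v+\mathbf h$ for
$\mathbf v$ in one factor shows that $|G(B)|^2$ is at most the proportion of
$\mathbf h\in L_p^j$ such that $\sum_kB_{ik}h_k\in L_p^\vee$ for all $i$.
The lattice $L_p$ has a unimodular orthogonal summand of rank at least
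$\rho$. So if $B$ has order $p^r$, this proportion is at most
$p^{-r\rho}$. With $s=\rho/2-j(j+1)/2$ we obtain
$$
|\alpha_p(T)-1|\le\sum_{r\ge1}p^{-rs},\qquad\text{hence}\qquad
\Bigl|\prod_p\alpha_p(T)-1\Bigr|\le\zeta(s)-1 .
$$
The function $2^s(\zeta(s)-1)$ is decreasing. It is less than $1.12$
at $s=6$ and less than $1.32$ at $s=4$, which gives both claims.
\end{proof}

\begin{lemma}\label{lem:delta}
For every Heegner divisor $P$ we have
$|\delta(P)/\beta(P)-1|\le2.4\,\eta<0.02$.
\end{lemma}

\begin{proof}
Let $R^*(m,\gamma)$ be the set of all $v\in\gamma+L$ with $Q(v)=-m$.
Apply \eqref{eq:siegel} with $j=1$ to the characteristic function of
$c_v(x)\le a$. By \eqref{eq:radial} and Lemmas~\ref{lem:unfold}
and~\ref{lem:local},
$$
|\delta(R^*(m,\gamma))/\beta(P)-1|\le2.3\,\eta .
$$
An imprimitive vector of $R^*(m,\gamma)$ lies in $pR^*(m/p^2,\gamma')$
for some prime $p$ and one of at most $p^\ell$ classes $\gamma'$ with
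$p\gamma'=\gamma$. Such vectors contribute at most
$$
1.02\,\beta(P)\sum_pp^{\ell-n}=1.02\,\beta(P)\sum_pp^{2-\rho}
<0.1\,\eta\,\beta(P). \qedhere
$$
\end{proof}

\subsection{The variance}

Let $P_i=P(m_i,\gamma_i)$, for $1\le i\le M$, be distinct Heegner divisors.
Write $R_i=R(m_i,\gamma_i)$ and $\beta_i=\beta(P_i)$.

\begin{proposition}\label{prop:variance}
Suppose that $M\le\sqrt D$, that $a_i^n\ge100$ for all $i$, and that
$V=\sum_i\beta_ia_i^n\ge1$. Then $N=\sum_iN_{R_i,a_i}$ satisfies
$$
\frac{\Var N}{(\mean N)^2}\le16\,\eta+34\,V^{2/n-1}.
$$
\end{proposition}

\begin{proof}
The function $N^2$ counts pairs $(v,v')\in R_i\times R_j$. The vectors
are primitive and the divisors are distinct, so a linearly dependent
pair has $i=j$ and $v'=\pm v$. Such pairs contribute at most $2N$.

For the other pairs we drop the primitivity condition and apply
\eqref{eq:siegel} for each value $b\in(\gamma_i,\gamma_j)+\ZZ$ of
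$(v,v')$. By Lemma~\ref{lem:local},
\begin{equation}\label{eq:second}
\mean N^2\le2\,\mean N+(1+10.6\,\eta)\sum_{i,j}\sum_bJ_{ij}(b).
\end{equation}
Here $J_{ij}$ is the density of the function $(v,v')$ on the region
$c_v\le a_i$, $c_{v'}\le a_j$ of the product of the two real quadrics.

Write $v=(u,w)$ and $v'=(u',w')$ as before, and fix $u$ and $u'$, hence
also $c=c_v$ and $c'=c_{v'}$. Then
$$
(v,v')=u\cdot u'-2\sqrt{m_im_j}\,cc'\,\xi,
$$
where $\xi$ is the scalar product of two independent uniform unit
vectors in $\RR^n$. The variable $\xi$ has a continuous density with
compact support, and its characteristic function is
$$
\chi(y)=\Gamma(n/2)\,(2/y)^{n/2-1}J_{n/2-1}(y)\qquad(y>0).
$$
The Bessel function is bounded by $1$. By Poisson summation, the sum of
the probability density of $(v,v')$ over any coset of $\ZZ$ is therefore at most
$$
1+2\zeta(n/2-1)\,\Gamma(n/2)\,\bigl(2\pi\sqrt{m_im_j}\,cc'\bigr)^{1-n/2}.
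$$
We integrate this against $\beta_i\beta_j\,d(c^n)\,d(c'^n)$, using
$\int_1^ac^{1-n/2}\,d(c^n)\le2a^{n/2+1}$, and find
\begin{equation}\label{eq:real}
\sum_bJ_{ij}(b)\le\beta_i(a_i^n-1)\,\beta_j(a_j^n-1)+\sqrt{E_iE_j},
\end{equation}
where, with $V_i=\beta_ia_i^n$,
$$
E_i=8\zeta(n/2-1)\,\beta_i^2\,\Gamma(n/2)(2\pi m_i)^{1-n/2}a_i^{n+2}
=64\pi^2\zeta(n/2-1)\,V_i\,\frac{m_ia_i^2}{n\sqrt D}.
$$

For $n\ge12$ we have $\Gamma(n/2+1)^{2/n}\le n/4$, so \eqref{eq:beta}
gives $m_ia_i^2\le nD^{1/n}V_i^{2/n}/8\pi$. As $8\pi\zeta(5)<27$, it
follows that $E_i\le27D^{1/n-1/2}V_i^{1+2/n}$. By H\"older's inequality
and the assumption on $M$,
$$
\Bigl(\sum_i\sqrt{E_i}\Bigr)^2
\le27\,\bigl(M/\sqrt D\bigr)^{1-2/n}V^{1+2/n}\le27\,V^{1+2/n}.
$$

Put $V'=\sum_i\beta_i(a_i^n-1)\ge0.99V$. Lemmas~\ref{lem:unfold}
and~\ref{lem:delta} give $\mean N\ge(1-2.4\eta)V'$. Moreover
$(1+10.6\eta)(1-2.4\eta)^{-2}\le1+16\eta$ for $\eta\le1/128$. So
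\eqref{eq:second} and \eqref{eq:real} yield
$$
\frac{\mean N^2}{(\mean N)^2}\le\frac{2.1}{V}
+(1+16\eta)\Bigl(1+\frac{27\,V^{2/n-1}}{0.99^2}\Bigr)
\le1+16\eta+34\,V^{2/n-1}. \qedhere
$$
\end{proof}

\section{Orders of vanishing}\label{sec:main}

In the next two subsections $F$ is a non-zero cusp form of weight
$k$, and
$$
f=\|F\|^{\alpha},\qquad\alpha=\frac1{2k}.
$$
This is a bounded continuous function on $X$ with $\mean f>0$.

\subsection{The spectral gap}

We use the following case of a theorem of Oh \cite[Theorem 1.1]{Oh}.
Let $\pi$ be a unitary representation of $\Sp_4(\RR)$ without non-zero
invariant vectors, and let $h$ be a unit vector fixed by the standard maximal
compact subgroup. For
$g_t=\operatorname{diag}(\mathrm e^{t/2},1,\mathrm e^{-t/2},1)$ one has
\begin{equation}\label{eq:oh}
|\langle\pi(g_t)h,h\rangle|\le\Xi(t)=1-\frac{t^2}{16}+O(t^4).
\end{equation}
Here $\Xi$ is Harish-Chandra's function, the radial eigenfunction with
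eigenvalue $1/4$ on the hyperbolic plane.

\begin{lemma}\label{lem:gap}
Every bounded smooth real function $\phi$ on $X$ satisfies
$\mean|\nabla\phi|^2\ge\frac n4\Var\phi$.
\end{lemma}

\begin{proof}
A real subspace of signature $(2,3)$ gives a homomorphism
$\Sp_4(\RR)\to G$ and an embedding of the Siegel upper half space of
degree two into $\cD$. There $(Z,\overline Z)$ is a constant multiple of
the determinant of the imaginary part. Hence $g_t$ moves the base point with unit
speed.

Regard $h=\phi-\mean\phi$ as a $K$-invariant function on
$\Gamma'\backslash G$. By Moore's ergodicity theorem \cite{Mo},
$\Sp_4(\RR)$ fixes no non-zero function of mean zero in
$L^2(\Gamma'\backslash G)$. Thus \eqref{eq:oh} gives
$$
\|\pi(g_t)h-h\|_2^2\ge\bigl(t^2/8+O(t^4)\bigr)\Var\phi .
$$
The left side is at most $t^2$ times the mean square of the derivative
of $h$ along the flow $g_t$. The group $K$ acts irreducibly on the real tangent
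space of $\cD$, which has dimension $2n$. So this mean square equals
$\mean|\nabla\phi|^2/2n$. Now let $t\to0$.
\end{proof}

\begin{proposition}\label{prop:flat}
We have $\Var f\le(\mean f)^2$.
\end{proposition}

\begin{proof}
Away from the zeros of $F$ we have
$i\partial\overline\partial\log\|F\|^2=-\frac k2\omega$, and hence
$\Delta\log\|F\|^2=-kn$, where $\Delta=\operatorname{div}\nabla$. For
$\varepsilon>0$ put $u=\log(\|F\|^2+\varepsilon)$ and
$\phi=\mathrm e^{\alpha u/2}$. Both functions are smooth and bounded.
As $u$ is a convex function of $\log\|F\|^2$ with derivative between
$0$ and $1$, we have $\Delta u\ge-kn$ everywhere.

Since $X$ is complete, there are compactly supported Lipschitz
functions $0\le\psi_j\le1$ that increase to $1$ and satisfy
$|\nabla\psi_j|\le1/j$. Multiply the inequality $\Delta u\ge-kn$ by
$\psi_j^2\phi^2$ and integrate by parts. For
$I_j=\mean(\psi_j^2\phi^2|\nabla u|^2)$ this gives
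$$
\alpha I_j\le kn\,\mean\phi^2+\frac2j\,(I_j\,\mean\phi^2)^{1/2}.
$$
Letting $j\to\infty$ we obtain
$$
\mean|\nabla\phi|^2=\frac{\alpha^2}4\,\mean(\phi^2|\nabla u|^2)
\le\frac{\alpha kn}4\,\mean\phi^2=\frac n8\,\mean\phi^2 .
$$
By Lemma~\ref{lem:gap}, $\Var\phi\le\frac12\mean\phi^2$, which is
equivalent to $\Var\phi\le(\mean\phi)^2$. Finally, $\phi$ tends to $f$
uniformly as $\varepsilon\to0$.
\end{proof}

\subsection{Growth in a tube}

For $q\ge1$ we put $H(q)=q-1-\log q$.

\begin{lemma}\label{lem:growth}
Suppose that $F$ vanishes to order at least $tk$ along $\cD_v$. If
$c>1$, $q>1$ and $qc\le1+t$, then
$$
B_v(f,qc)\ge\mathrm e^{H(q)/2}\,B_v(f,c).
$$
\end{lemma}

\begin{proof}
Let $b=\lceil tk\rceil$. On each disc \eqref{eq:disc} the function
$F(Z(z))/z^b$ is holomorphic, so the $\alpha$-th power of its modulus
is subharmonic. Hence the mean of $|F(Z(z))|^\alpha|z|^{-\alpha tk}$
over a circle about $0$ is a non-decreasing function of the radius.
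We average this over $\Gamma'_v\backslash\Phi_v$, whose measure is
invariant under rotation of $(e_1,e_2)$. By \eqref{eq:ondisc}, and because
$\alpha k=1/2$, it follows that $B_v(f,c)\Psi(c)^{-1/2}$ is
non-decreasing, where
$$
\Psi(c)=|z|^t(1-|z|^2)=\Bigl(\frac{c-1}{c+1}\Bigr)^{t/2}\frac2{c+1}.
$$
For $1<y\le1+t$ we have
$$
(\log\Psi)'(y)=\frac{1+t-y}{y^2-1}\ge\frac{1+t-y}{y^2}.
$$
Integration from $c$ to $qc$ gives
$$
\log\frac{\Psi(qc)}{\Psi(c)}\ge\frac{1+t}{qc}\,(q-1)-\log q\ge H(q).
\qedhere
$$
\end{proof}

\subsection{The main estimate}

We first prove a version with free parameters.

\begin{proposition}\label{prop:param}
Let $W\ge100$, $0<\sigma<1$ and $q>1$ satisfy
\begin{equation}\label{eq:param}
\sigma^2\ge16\eta+34\,W^{2/n-1},\qquad
H(q)>2\log\frac{1+\sigma}{(1-\sigma)(1-1/W)},
\end{equation}
and put $\kappa=qW^{1/n}$. Let $P_1,\dots,P_M$ be distinct Heegner
divisors with $M\le\sqrt D$. If $(t_i)$ is attained, then
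$$
\sum_i\beta_i\bigl((1+t_i)^n-1\bigr)\le\kappa^n\Bigl(1+\frac{2.05}{\kappa-1}\Bigr).
$$
\end{proposition}

\begin{proof}
Let $F$ attain $(t_i)$. We may assume that $F$ is a cusp form. Indeed,
if $F_0$ is a fixed non-zero cusp form, then the forms $F^jF_0$ attain
tuples converging to $(t_i)$, and the asserted inequality passes to
the limit.

Let $I$ be the set of $i$ with $1+t_i\ge\kappa$. We claim that
\begin{equation}\label{eq:claim}
\sum_{i\in I}\beta_i(1+t_i)^n<\kappa^n .
\end{equation}
Suppose not. For $i\in I$ put $a_i=(1+t_i)/q$. Then $a_i^n\ge W$ and
$\sum_{i\in I}\beta_ia_i^n\ge W$. Consider the two counting functions
$$
N^-=\sum_{i\in I}N_{R_i,a_i},\qquad N^+=\sum_{i\in I}N_{R_i,qa_i}.
$$
By Proposition~\ref{prop:variance}, both satisfy
$\Var N^\pm\le\sigma^2(\mean N^\pm)^2$. Proposition~\ref{prop:flat}
and the Cauchy--Schwarz inequality now give
\begin{equation}\label{eq:close}
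(1-\sigma)\,\mean f\le\frac{\mean(fN^\pm)}{\mean N^\pm}\le(1+\sigma)\,\mean f .
\end{equation}

On the other hand, for $v\in R_i$ Lemma~\ref{lem:growth} gives
$$
\int_1^{qa_i}\!B_v(f,c)\,d(c^n)\ge q^n\int_1^{a_i}\!B_v(f,qc)\,d(c^n)
\ge q^n\mathrm e^{H(q)/2}\int_1^{a_i}\!B_v(f,c)\,d(c^n).
$$
So $\mean(fN^+)\ge q^n\mathrm e^{H(q)/2}\,\mean(fN^-)$ by
Lemma~\ref{lem:unfold}. The same lemma, together with $a_i^n\ge W$, shows
that $\mean N^+\le q^n(1-1/W)^{-1}\mean N^-$. In view of
\eqref{eq:close} we conclude that
$$
\mathrm e^{H(q)/2}(1-1/W)\le\frac{1+\sigma}{1-\sigma}.
$$
This contradicts \eqref{eq:param} and proves \eqref{eq:claim}.

For $i\notin I$, convexity gives $(1+t_i)^n-1\le t_i\kappa^n/(\kappa-1)$.
By Lemma~\ref{lem:delta} we have $\deg P_i\ge0.49\beta_i$, so
Proposition~\ref{prop:known} implies $\sum_i\beta_it_i\le2.05$. Adding
these terms to \eqref{eq:claim} completes the proof.
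\end{proof}

\begin{theorem}[Main estimate]\label{thm:main}
Let $L$ be an even lattice of signature $(2,n)$ with $\rho\ge14$. Let
$P_1,\dots,P_M$ be distinct Heegner divisors with $M\le|\det L|^{1/2}$,
let $t_1,\dots,t_M\ge0$, and put
$$
S=\sum_{i=1}^M\beta(P_i)\bigl((1+t_i)^n-1\bigr),\qquad
C(n,\rho)=n^7\Bigl(1+\frac8n+11\cdot2^{-\rho/8}\Bigr)^n .
$$
If $S\le0.98$, then $(t_i)$ is attained. If $(t_i)$ is attained, then
$S\le C(n,\rho)$. In particular, every Heegner divisor $P$ satisfies
\begin{equation}\label{eq:single}
1+\frac{0.98}{\beta(P)}\le\bigl(1+\mu(P)\bigr)^n\le1+\frac{C(n,\rho)}{\beta(P)} .
\end{equation}
\end{theorem}

\begin{proof}
The first statement follows from Proposition~\ref{prop:known}, since
$\deg P\le1.02\,\beta(P)$ by Lemma~\ref{lem:delta}. For the second we
apply Proposition~\ref{prop:param} with
$$
W=n^6,\qquad\sigma^2=16\eta+3n^{-4},\qquad q=1+\frac8n+11\cdot2^{-\rho/8}.
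$$
As $n\ge12$, we have $34W^{2/n-1}\le34n^{-5}<3n^{-4}$, which is the
first condition in \eqref{eq:param}.

Next, $n^{-2}<\sigma<0.354$, so
the right side of the second condition is at most
$4.19\sigma+2.1n^{-6}<4.2\sigma$. Define $y>0$ by $y^2/2=4.2\sigma$.
From $1+y+y^2/2\le\mathrm e^y$ we get $H(1+y+y^2/2)\ge4.2\sigma$. Also
$$
y+y^2/2\le5.4\sqrt\sigma\le5.4\bigl(2\cdot2^{-\rho/8}+3^{1/4}/n\bigr)\le q-1 .
$$
Since $H$ is increasing, the second condition holds. Finally,
$\kappa^n=n^6q^n$, and $\kappa-1\ge8/n$ implies $1+2.05/(\kappa-1)\le n$.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{The lattices $L_{2d}$}

The moduli space of quasi-polarised K3 surfaces of degree $2d$ is
$\cF_{2d}=\Gamma\backslash\cD$ for the lattice
$$
L_{2d}=2U\oplus2E_8(-1)\oplus\langle-2d\rangle .
$$
Here $n=19$, $D=2d$ and $\rho=20$. By Eichler's criterion, the
$P(m,\gamma)$ are exactly the irreducible Noether--Lefschetz divisors.
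The very general surface in $P(m,\gamma)$ has Picard lattice of
determinant $-e$, where $e=4dm$. The nodal divisor is $P(1,0)$.
Formula \eqref{eq:beta} becomes
\begin{equation}\label{eq:betaK3}
\beta(P)=C_0\,m^{19/2}d^{-1/2}=2^{-19}C_0\,e^{19/2}d^{-10},
\end{equation}
where $C_0=(2\pi)^{21/2}/(\sqrt2\,\Gamma(21/2))$ lies between $149$ and $151$.

Let $s(P)$ be the infimum of the rational numbers $s$ for which
$s\lambda-P$ is $\QQ$-linearly equivalent to an effective
$\QQ$-divisor on $\cF_{2d}$. By the Koecher principle, sections of
multiples of $\lambda$ are modular forms. Hence $s(P)=r/\mu(P)$, where
$r\in\{1,2\}$ is the ramification index of $\cD\to\cF_{2d}$ over $P$.

\begin{theorem}\label{thm:K3}
For $L=L_{2d}$, Theorem~\ref{thm:main} holds with $4.4^{19}$ in place
of $C(n,\rho)$. For every $d\ge1$ and every irreducible
Noether--Lefschetz divisor $P\subset\cF_{2d}$,
$$
s(P)\asymp\max\bigl(e^{1/2}d^{-10/19},\ e^{19/2}d^{-10}\bigr)
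$$
with absolute implied constants. For the nodal divisor we have
$s(P)\asymp d^{-1/38}$, and more precisely
$$
0.76\,d^{1/38}\le1+\mu(P)\le3.4\,d^{1/38}.
$$
\end{theorem}

\begin{proof}
In Proposition~\ref{prop:param} take $W=10^4$, $\sigma=0.157$ and
$q=2.6$. We have $\eta=2^{-10}$, so
$16\eta+34W^{-17/19}<0.0246<\sigma^2$. The right side of the second
condition in \eqref{eq:param} is less than $0.634$, whereas
$H(2.6)>0.644$. Now $4.22<\kappa<4.23$, so
$\kappa^{19}(1+2.05/(\kappa-1))<4.4^{19}$. This proves the first
statement.

It follows from \eqref{eq:single} that $\mu(P)\asymp\beta(P)^{-1/19}$
if $\beta(P)\le1$, and that $\mu(P)\asymp\beta(P)^{-1}$ if
$\beta(P)\ge1$. Together with \eqref{eq:betaK3} this gives the formula
for $s(P)$. For $m=1$ we obtain
$$
\frac{0.98}{151}\sqrt d\le(1+\mu(P))^{19}\le1+\frac{4.4^{19}}{149}\sqrt d,
$$
and the last assertion follows on taking $19$-th roots.
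\end{proof}

For example, the unigonal divisor has $e=1$. Its slope therefore has
order $d^{-10/19}$, whereas the volume of the divisor gives only a
lower bound of order $d^{-10}$.

\subsection{Lattices of large rank}

When $n$ and $\rho$ are large, the two sides of \eqref{eq:single} have
asymptotically equal $n$-th roots. We then obtain the constant as well as
the order of magnitude.

\begin{corollary}\label{cor:large}
For every even lattice of signature $(2,n)$ with $\rho\ge14$ and every
Heegner divisor $P=P(m,\gamma)$,
$$
1+\mu(P)=\max\Bigl(1,\ |\det L|^{1/2n}\sqrt{\frac n{4\pi\mathrm e\,m}}\,\Bigr)
\Bigl(1+O\Bigl(\frac{\log n}n+2^{-\rho/8}\Bigr)\Bigr),
$$
with an absolute implied constant. In particular, for the divisor of
$(-2)$-vectors of the even unimodular lattice $II_{2,n}$,
$$
\mu(P)=\sqrt{\frac n{4\pi\mathrm e}}-1+O\Bigl(\frac{\log n}{\sqrt n}\Bigr).
$$
\end{corollary}

\begin{proof}
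By \eqref{eq:single}, the ratio of $1+\mu(P)$ to
$\max(1,\beta(P)^{-1/n})$ lies between $0.98^{1/n}$ and
$(1+C(n,\rho))^{1/n}$. The latter is $1+O(n^{-1}\log n+2^{-\rho/8})$.
Stirling's formula applied to \eqref{eq:beta} gives
$$
\beta(P)^{-1/n}=D^{1/2n}\sqrt{\frac n{4\pi\mathrm e\,m}}\,
\Bigl(1+O\Bigl(\frac{\log n}n\Bigr)\Bigr).
$$
For $II_{2,n}$ we have $D=m=1$ and $\rho=n+2$.
\end{proof}

\end{document}
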